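# Rigidity of Circle Maps with Infinitely Many Singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $C^{1+\beta}$ rigidity, for rotation numbers of bounded type, for circle homeomorphisms whose criticality is distributed according to an arbitrary finite measure. The critical points may have any real orders and may form an infinite dense set. They may coexist with breaks and cusps of small total size. Every such distribution is realized.

## 1. Introduction

A class of circle homeomorphisms is *rigid* if topological conjugacies that respect the singularities are automatically smooth. Herman [H] proved rigidity for smooth diffeomorphisms with rotation number of bounded type. For analytic maps with one critical point of odd order it is due to de Faria and de Melo [FM], and was extended to all irrational rotation numbers by Yampolsky [Ya] and Khanin and Teplinsky [KT]. Guarino and de Melo [GM] proved it for $C^3$ maps of bounded type, and Guarino, Martens and de Melo [GMM] treated $C^4$ maps of arbitrary type. The paper [GM] ends by asking what happens with several critical points.

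These results on critical maps rest on holomorphic dynamics, as do their extensions to orders close to an odd integer [GY1] and to two cubic critical points [ESY, EG, GY2]. Maps with breaks have a separate theory, built on Möbius transformations [KK, GGY]. Neither theory applies to maps with infinitely many critical points, or to maps that combine different kinds of singularities. This article gives a real-variable proof of rigidity that covers both situations.

To compose infinitely many singularities we generate them by a flow. Let $\mathbb T=\mathbb R/\mathbb Z$. Fix $1$-periodic functions $V$ and $W$, smooth outside $\mathbb Z$, with
$$V(x)=x\log|x|,\qquad W(x)=|x|\qquad\text{for } |x|\le 1/4,$$
and write $V_p=V(\cdot-p)$, $W_p=W(\cdot-p)$. Near $0$, the time-$\tau$ map of $V$ is $x\mapsto\operatorname{sgn}(x)|x|^{e^\tau}$. This is a critical point if $\tau>0$ and a cusp if $\tau<0$. The time-$\tau$ map of $W$ has a break. A *singular flow* is the flow of
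$$\dot x=v_t(x)=u_t(x)+\int_{\mathbb T}V_p(x)\,d\nu_t(p)+\int_{\mathbb T}W_p(x)\,d\kappa_t(p). \tag{1.1}$$
Here $u_t$ is a $C^3$ function on $\mathbb T$, and $\nu_t,\kappa_t$ are finite signed measures. All three are bounded, measurable and $1$-periodic in $t$. The field is log-Lipschitz, so its time-one map $f$ is a circle homeomorphism. Let $\rho$ be the rotation number of $f$, and put $\nu=dt\,\nu_t$ and $\kappa=dt\,\kappa_t$ on $\mathbb T^2$.

We call the flow *$M$-bounded* if, for all $t$ and all $k\geq1$,
$$\|u_t'\|_{C^2}\le M,\quad |\nu_t|(\mathbb T)+|\kappa_t|(\mathbb T)\le M,\quad \nu^+(\mathbb T^2)\ge \frac1M,\quad \operatorname{dist}(k\rho,\mathbb Z)\ge \frac1{Mk}.$$
Its *defect* is $\nu^-(\mathbb T^2)+|\kappa|(\mathbb T^2)$, the total size of its cusps and breaks. A *conjugacy* between two singular flows is a $1$-periodic family of orientation-preserving circle homeomorphisms $h_t$ sending solutions to solutions. It is determined by $h_0$, which can be any conjugacy between the time-one maps.

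**Theorem A (Main result).** *For every $M$ there are $\varepsilon,\beta>0$ with the following property. Let $h_t$ be a conjugacy between two $M$-bounded singular flows of defect at most $\varepsilon$. If $(h_t)_*\nu_t=\tilde\nu_t$ and $(h_t)_*\kappa_t=\tilde\kappa_t$ for almost every $t$, then every $h_t$ is a $C^{1+\beta}$ diffeomorphism.*

The positive part of $\nu$ may be large, and it may be atomic, singular continuous or a mixture. The constants do not depend on the number of singularities or on the distances between them.

A *linearization* of a flow is a conjugacy $H_t$ from the linear flow $\dot b=\rho$ to it.

**Theorem B.** *Let $\rho,u_t,\nu^0_t,\kappa^0_t$ satisfy the bounds of Theorem A. Then there is a singular flow with rotation number $\rho$, smooth part $u_t+\mathrm{const}$, and a linearization $H_t$ such that $\nu_t=(H_t)_*\nu_t^0$ and $\kappa_t=(H_t)_*\kappa^0_t$.*

Thus each pair of measures on the linear torus determines a non-empty $C^{1+\beta}$ conjugacy class, independent of the smooth part. For example, any orders $\alpha_i>1$ with $\sum\log\alpha_i<\infty$ can be placed at any sequence of distinct points, even a dense one (Section 7). The simplest case of Theorem A contains the $C^{1+\beta}$ conjugacy of [GM], and answers the question of [GM] for bounded type.

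**Corollary C.** *Let $f,\tilde f$ be $C^3$ circle homeomorphisms, each with a finite non-empty set of non-flat critical points of real orders $>1$, and with rotation number of bounded type. A conjugacy that maps the critical points of $f$ onto those of $\tilde f$, preserving orders, is $C^{1+\beta}$ for some $\beta>0$.*

Here $f$ is $C^3$ away from its critical points, and non-flat of order $\alpha$ at $c$ means $f=f(c)+\operatorname{sgn}(\psi)|\psi|^\alpha$ near $c$, where $\psi$ is a $C^3$ local diffeomorphism with $\psi(c)=0$.

We now describe the proof. We measure the distance between the two flows by the relative entropy of their Liouville measures. The field $x\log|x|$ can only increase this entropy, at a rate that controls the distortion of $h_t$ at the singular point (Lemma 4.1). On the other hand, the entropy of a finite grid of solutions is bounded in time, so its mean rate of growth is zero. Comparing two grids bounds the total distortion at all intermediate scales by the distortion at the two extreme scales. This forces exponential decay.

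Several ingredients are classical. The Liouville measure is Bonahon's current [B], and comparing two such currents is the idea behind Thurston's metric [W]. The entropy is closely related to the Hilbert–Schmidt norm attached to a composition operator on $H^{1/2}$ [NS, HS]. Section 3 adapts the cross-ratio method of Yoccoz, Herman and Świątek [Yo, S]; see [EF] for finitely many critical points.

In Section 2 we reduce Theorem A to an exponential estimate, Theorem D. Section 3 proves real bounds, Section 4 treats the model singularity, and Section 5 studies the entropy of a grid. Theorem D is proved in Section 6, and Theorem B and Corollary C in Section 7. Section 8 says what the method does not reach.

## 2. A first reduction of the main result

We work with lifts to $\mathbb R$. The notation $X\lesssim Y$ means $X\le CY$ with $C=C(M)$.

**Proposition 2.1 (Real bounds).** *If the defect is small enough in terms of $M$, an $M$-bounded flow has a linearization $H_t$, and each $H_t$ is $K$-quasisymmetric with $K=K(M)$.*

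Fix two flows as in Theorem A. The second is linearized by $h_t\circ H_t$, so the $h_t$ are uniformly quasisymmetric. At a given time $t$, the *combinatorial length* of an interval $I$ is $\|I\|=|H_t^{-1}(I)|$, and its *level* is $\log_2(1/\|I\|)$. The flow preserves both. By quasisymmetry there is $\lambda<1$ such that, if $I\subset J$ have levels $l\geq i$, then
$$|I|\lesssim\lambda^{l-i}|J|,\qquad |h_tI|\lesssim\lambda^{l-i}|h_tJ|. \tag{2.1}$$

For a homeomorphism $\varphi$ put $k_\varphi(I)=\log(|\varphi I|/|I|)$, and write $k=k_{h_t}$. For $n\geq0$ let $d_n$ be the supremum of $|k(I)-k(J)|$, over all times and all adjacent $I,J$ with levels in $[n-2,n+2]$. The sequence $d_n$ is bounded.

**Theorem D.** *If $\varepsilon$ is small enough, there is $\theta=\theta(M)>0$ such that $d_n\lesssim 2^{-\theta n}$.*

*Proof that Theorem D implies Theorem A.* As $I$ shrinks to $x$, $k(I)$ converges exponentially in the level. So $Dh_t(x)$ exists and is positive, and $|\log Dh_t(x)-\log Dh_t(y)|\lesssim\|[x,y]\|^\theta$. Finally, $H_t^{-1}$ is uniformly Hölder. ∎

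We will use the slowly varying majorant
$$D_n=2^{-\gamma n}+\sum_{j\ge0}2^{-\gamma|n-j|}d_j\qquad(n\in\mathbb R),$$
which satisfies $D_j\le2^{\gamma|j-n|}D_n$. The number $\gamma=\gamma(M)>0$ is fixed and small compared with $\log(1/\lambda)$. When $\lambda^m$ is multiplied by a polynomial in $m$ or by $2^{C\gamma m}$, we absorb that factor by increasing $\lambda$. This happens finitely many times, and we always have $\lambda^n\lesssim D_n^2$ for $n\ge0$.

Chaining through intermediate levels gives, for intersecting intervals of levels $i\le l$,
$$|k(I)-k(J)|\lesssim 2^{2\gamma(l-i)}\min(D_i,D_l).\tag{2.2}$$
Also, $e^{k(J)}$ is the weighted mean of $e^{k}$ over the pieces of any partition of $J$. Hence, if $J$ has level $i$ and $I$ is obtained by removing end pieces of level at least $l\ge i+2$, then
$$|k(I)-k(J)|\lesssim\lambda^{l-i}D_i.\tag{2.3}$$

## 3. The Liouville measure and real bounds

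Let $dL=dx\,dy/(x-y)^2$. For consecutive intervals $I,G,J$ with union $T$, the *box* $B=I\times J$ has mass
$$m=L(B)=\log(1+\chi),\qquad \chi=\frac{|I|\,|J|}{|G|\,|T|}.$$
If the four endpoints move with a vector field $v$, then
$$\dot m=\int_B\sigma_v\,dL,\qquad \sigma_v(x,y)=v'(x)+v'(y)-2\,\frac{v(x)-v(y)}{x-y}.\tag{3.1}$$
For a $C^3$ field, $|\sigma_v|\lesssim|x-y|^2$. For $v=x\log|x|$,
$$\sigma_v=2-\frac{x+y}{x-y}\log\Big|\frac xy\Big|,$$
which is at most $2$, and is negative when $xy>0$. For $Z\in\{V_p,W_p\}$ and $|T|\le10$ we therefore have the following facts.

1. $\sigma_{V_p}\le C$ everywhere.
2. If $T$ misses $p+\mathbb Z$, then on $B$ we have $\sigma_{V_p}\le C|x-y|^2$ and $|\sigma_Z|\lesssim(|T|/\operatorname{dist}(T,p+\mathbb Z))^2$.
3. If $m\le1$, the field $Z$ gives $|\dot m|\lesssim m(1+|\log m|)$.

To see (3), suppose $|I|\le|J|$. Both factors of $\chi=(|I|/|G|)(|J|/|T|)$ are then at most $6$. Since $Z$ is a Zygmund function, the logarithmic derivative of each factor is at most a constant times $1+|\log(\text{factor})|$.

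Bounded type enters through two standard properties. Consider an interval of combinatorial length $\delta$ carried by the flow.

* During a time $O(1/\delta)$, its positions at times congruent to a given $t$ modulo $1$ cover each point of $\mathbb T$ a bounded number of times. We call these positions *passes*.
* Within a time $O(1/\delta)$, some pass lies inside any prescribed interval of combinatorial length $3\delta$.

*Proof of Proposition 2.1.* Let $A_t$ be Poincaré's semiconjugacy to the linear flow, and let $H_t(b)=\min A_t^{-1}(b)$. The curves $H_t(b+\rho t)$ are solutions. We use intervals of the form $[H_t(b),H_t(b')]$, with combinatorial length $b'-b$.

We show that adjacent intervals of equal combinatorial length are $K$-comparable. This is clear for lengths at least $1$. Assuming it for lengths at least $10\delta$, we prove it for length $5\delta$, with a constant that does not depend on $K$. This closes the induction.

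Follow $I,G,J$, each of combinatorial length $3\delta$, for a time $O(1/\delta)$. We bound the growth of $\log m$ while $m\le1$.

By (1), (2) and bounded overlap, $u$ and $\nu^+$ contribute at most a constant. Next consider $\nu^-$ and $\kappa$. Each point $p$ has boundedly many passes within combinatorial distance $200\delta$, and (3) applies to them. By (2), bounded overlap and the induction hypothesis, the other passes contribute at most $C(K)$ in total. So $y=\log^+(1/m)$ satisfies
$$-\dot y\le a(t)+b(t)y,\qquad \int a\le C+C(K)\varepsilon,\qquad\int b\le C\varepsilon.$$
Suppose $C(K)\varepsilon\le1$. By Gronwall's inequality, a lower bound for $m$ at the final time gives one at the initial time, independent of $K$.

Fix $t$. Choose $G$ whose length is at most twice the infimum over intervals of combinatorial length $3\delta$ at time $t$. With its two neighbours it has $\chi\ge1/8$. Any interval $G'$ of combinatorial length $\delta$ at time $t$ has a pass inside $G$ within time $O(1/\delta)$. Pulling the box back, we get $\chi\gtrsim1$ for a box whose middle interval contains $G'$.

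Since $\chi\le\min(|I|,|J|)/|G|$, it follows that $|G'|\lesssim|J'|$ for both intervals $J'$ of combinatorial length $5\delta$ adjacent to $G'$. Apply this successively to the five parts of an interval of combinatorial length $5\delta$, starting from one end. This proves the claim. In particular $H_t$ has no jumps, so it is a homeomorphism. ∎

## 4. The model inequality

In this section the vector field is $x\log|x|$ or $|x|$ on the whole line. We label these cases $V$ and $W$.

For a pair $X=\pm e^\tau$, $Y=\pm e^{\tau'}$ put $s=\tau-\tau'$. We use the index $+$ if $X,Y$ are on the same side of $0$, and $-$ otherwise. Then $dL=L_\pm(s)\,d\tau\,d\tau'$, where
$$\ell_+=\log|\sinh\tfrac s2|,\quad \ell_-=\log\cosh\tfrac s2,\quad L_+=\frac1{4\sinh^2\frac s2},\quad L_-=\frac1{4\cosh^2\frac s2}.$$
Note that $L_\pm'=-2\ell_\pm'L_\pm$. For $V$ we have $\sigma_\pm=2-2s\ell'_\pm(s)$. For $W$ we have $\sigma_+=0$ and $\sigma_-=-2\operatorname{sgn}(X)\tanh(s/2)$.

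Let $\varphi$ be a quasisymmetric homeomorphism fixing $0$. Put
$$w(X)=\log\frac{\varphi(X)}X,\qquad \tilde s=s+w(X)-w(Y),\qquad\sigma^\varphi=\sigma\circ(\varphi\times\varphi).$$
Since $k_\varphi([X,Y])=\frac12(w(X)+w(Y))+\ell(\tilde s)-\ell(s)$, we get
$$2\sigma k_\varphi-\sigma^\varphi+\sigma=\sigma\,(w(X)+w(Y))+g(s)\,(w(X)-w(Y))+\Phi(s,\tilde s).\tag{4.1}$$
Here $\Phi$ is the remainder in the first-order Taylor expansion, at $\tilde s=s$, of
$$\Gamma(s,\tilde s)=2\sigma(s)\big(\ell(\tilde s)-\ell(s)\big)-\sigma(\tilde s)+\sigma(s),$$
and $g=2\sigma\ell'-\sigma'$. Thus $gL=-(\sigma L)'$. Direct integration gives, for each $X$,
$$\sum_\pm\int(\sigma_\pm+g_\pm)L_\pm\,ds=0.\tag{4.2}$$
For the field $V$,
$$\partial_{\tilde s}^2\Phi_\pm=\mp2L_\pm(\tilde s)\big(\sigma_\pm(s)+\sigma_\pm(\tilde s)\big).\tag{4.3}$$
For $W$ this second derivative is bounded.

Consider the three intervals with endpoints in $\{0,X,Y\}$. Let $\delta_\varphi$ be the oscillation of $k_\varphi$ over them. For a second map $\psi$, let $\delta_{\varphi\psi}$ be the maximum of $|k_\varphi-k_\psi|$ over them. Put
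$$E=\min\Big(1,\frac{|X-Y|}{\operatorname{dist}(0,[X,Y])}\Big)^2,\qquad \sigma^*_\varphi=(1+|s|)\big(E+E\circ(\varphi\times\varphi)\big).$$
Then, with constants depending only on the quasisymmetry constants,
$$\begin{gathered}|\sigma|\lesssim\sigma^*_\varphi,\qquad|\sigma^\varphi-\sigma|\lesssim\sigma^*_\varphi\delta_\varphi,\qquad|\Phi_\varphi|\lesssim\sigma^*_\varphi\delta_\varphi^2,\\ |\Phi_\varphi-\Phi_\psi|\lesssim(\sigma^*_\varphi+\sigma^*_\psi)(\delta_\varphi+\delta_\psi)\,\delta_{\varphi\psi}.\end{gathered}\tag{4.4}$$
Indeed, for pairs on one side with $s$ small, $\sigma\sim-s^2/6$ and $|\log(\tilde s/s)|\lesssim\delta_\varphi$, and (4.3) gives $|\tilde s\,\partial_{\tilde s}\Phi|\lesssim(s^2+\tilde s^2)|\log(\tilde s/s)|$. For all other pairs, $|\tilde s-s|\le\delta_\varphi$ and $|\partial^2_{\tilde s}\Phi|\lesssim1+|s|$.

Write $w_1(\tau)=w(e^\tau)$ and $w_2(\tau)=w(-e^\tau)$. For $Z\in\{V,W\}$ define $Q_Z(\varphi)=\iint_{\mathbb R^2}\Phi\,dL$, and put
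$$\mathcal O(\varphi)=\sum_{i=1,2}\iint_{|\tau-\tau'|\le1}\big(w_i(\tau)-w_i(\tau')\big)^2d\tau\,d\tau'+\int(w_1-w_2)^2d\tau.$$

**Lemma 4.1.** *Let $\varphi$ be piecewise affine and $K$-quasisymmetric. Suppose that it is linear on a neighbourhood of $0$, and linear outside a compact set. Then $Q_V(\varphi)\ge c(K)\,\mathcal O(\varphi)$ with $c(K)>0$.*

*Proof.* Adding a constant to $w$ changes nothing, so assume $w=0$ near $X=0$. The constant value near infinity can be brought to zero linearly over $\tau\in[P,2P]$. By (4.4) this changes $Q_V$ by $O(1/P)$. So we may assume that $w_1,w_2$ are Lipschitz with compact support and that $\varphi$ is bi-Lipschitz. Since $gL$ is odd and integrable, $Q_V=\iint\Gamma\,dL$.

Let $C_+(\xi)=\coth\pi\xi$, $C_-(\xi)=1/\sinh\pi\xi$ and $\dot C_\pm=\xi C'_\pm$. We use the classical formulas
$$\ell_\pm(\tilde s)-\ell_\pm(s)=\int_0^\infty(\cos\xi s-\cos\xi\tilde s)\,C_\pm(\xi)\frac{d\xi}\xi,\qquad \widehat{L_\pm}(\eta)=\mp\pi\eta\, C_\pm(\eta).$$
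For $L_+$ the transform is a finite part, and only differences of its values will be needed. Since $\sigma=2-2s\ell'$ and $\sigma L=L+(sL)'$, we obtain
$$\Gamma_\pm L_\pm=\int_0^\infty(\cos\xi s-\cos\xi\tilde s)\,N^\pm_\xi(s)\,\frac{2\,d\xi}\xi,\qquad N_\xi^\pm=C_\pm(\xi)\sigma_\pm L_\pm-\dot C_\pm(\xi)L_\pm .$$
Moreover $\widehat{N_\xi^\pm}(\eta)=\mp\pi P_\pm(\xi,\eta)$, where
$$P_\pm(\xi,\eta)=-\eta\,\big[C_\pm(\xi)\dot C_\pm(\eta)+\dot C_\pm(\xi)C_\pm(\eta)\big].$$

Fix $\xi$ and let $F_i(\tau)=e^{i\xi\tau}(e^{i\xi w_i(\tau)}-1)$. We have $2(1-\cos\xi w_i)=|F_i|^2$. So for an even integrable kernel $N$, and for $\tilde s=s+w_i(\tau)-w_j(\tau')$, Plancherel's formula gives
$$\iint N(s)(\cos\xi s-\cos\xi\tilde s)\,d\tau\,d\tau'=\frac1{2\pi}\int\Big[\widehat N(\xi)\frac{|\widehat F_i|^2+|\widehat F_j|^2}2-\widehat N(\eta)\operatorname{Re}\big(\widehat F_i\overline{\widehat F_j}\big)\Big]d\eta .$$
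For $i=j$ this extends to $L_+$ by truncation, because $F_i$ is Lipschitz and $\cos\xi s-\cos\xi\tilde s=O(s^2)$.

Sum over $i,j$. The terms containing $\widehat N(\xi)$ cancel, because $C_+^2-C_-^2=1$ implies $P_+(\xi,\xi)=P_-(\xi,\xi)$. We are left with
$$Q_V=\int_0^\infty\frac{d\xi}{2\xi}\int\Big[(P_+-P_-)|\widehat F_1+\widehat F_2|^2+(P_++P_-)|\widehat F_1-\widehat F_2|^2\Big]d\eta.\tag{4.5}$$

The functions $P_\pm$ are even in $\eta$. For $\eta>0$ put $a=\tanh(\pi\xi/2)$, $b=\tanh(\pi\eta/2)$ and $e(\xi)=\pi\xi/\sinh\pi\xi$. Then
$$P_+-P_-=\frac{\eta\,(a^2-b^2)(e(\eta)-e(\xi))}{2ab},\qquad P_++P_-=\frac{\eta\,(1-a^2b^2)(e(\eta)+e(\xi))}{2ab}.$$
Since $e$ is decreasing and $|a^2-b^2|\le1-a^2b^2$, we have
$$0\le P_+-P_-\le P_++P_-.$$
To justify the exchange of integrals in (4.5), insert a factor $e^{-\epsilon\xi}$ and let $\epsilon\to0$. The left side converges by dominated convergence, since $\varphi$ is bi-Lipschitz. The right side converges by monotone convergence.

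Regard $Q_V$ as a function of $(w_1,w_2)$. The last inequality and (4.5) give
$$Q_V(w_1,w_2)\ge\tfrac12\big(Q_V(w_1,w_1)+Q_V(w_2,w_2)\big).$$
When the two sides carry the same function, the integrand is $2(\Phi_+L_++\Phi_-L_-)$. We have $\sigma_-\ge\sigma_+$ and $\sigma_+\le0$. So (4.3) shows that the second derivative of this integrand in $\tilde s$ is at least
$$4\big(L_+(s)L_+(\tilde s)-L_-(s)L_-(\tilde s)\big)\big(|\sigma_+(s)|+|\sigma_+(\tilde s)|\big).$$
This is non-negative, and it is bounded below for $|s|\le1$ and $\tilde s$ bounded. Hence $Q_V$ controls the first term of $\mathcal O$.

Finally, $|w_1-w_2|\le C(K)$. Restrict (4.5) to $\xi\in[\xi_0,2\xi_0]$ with $\xi_0=\xi_0(K)$ small. There $\|F_1-F_2\|_2^2\gtrsim\int(w_1-w_2)^2$, and $P_++P_-\gtrsim1$ for $|\eta|\le2$. The remaining part $\int_{|\eta|>2}|\widehat F_i|^2$ is bounded by a constant times the first term of $\mathcal O$. So $Q_V$ controls the second term too. ∎

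## 5. The entropy of a grid

At time $t$ consider the grid $H_t(a+2^{-n}\mathbb Z)$. Let $B=I\times J$ range, modulo integer translations, over pairs of disjoint closed grid intervals. Put $m=L(B)$, $\tilde B=h_tI\times h_tJ$ and $\tilde m=L(\tilde B)$. Define
$$\mathcal E_n(t,a)=\sum_B\Big(\tilde m-m-m\log\frac{\tilde m}m\Big).$$
This function is periodic in both variables, and Lipschitz along the lines $(t,a+\rho t)$. By (3.1) its derivative along these lines is $\mathcal T_n(v_t,\tilde v_t)$, where
$$\mathcal T_n(v,\tilde v)=\sum_B\Big[\Big(1-\frac m{\tilde m}\Big)\int_{\tilde B}\sigma_{\tilde v}\,dL-\log\frac{\tilde m}m\int_B\sigma_v\,dL\Big].$$
Therefore
$$\int_0^1\!\!\int_0^1\mathcal T_n(v_t,\tilde v_t)\,da\,dt=0.\tag{5.1}$$
The expression $\mathcal T_n$ is linear in the pair $(v,\tilde v)$, so each singular point can be studied separately.

Fix $t,a$ and a point $p$, and write $h=h_t$. Let $\varphi_n$ be the piecewise affine map that agrees with $h$ on the grid. These maps are uniformly quasisymmetric. By (2.2) and (2.3), an interval $I$ of level $l$ satisfies
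$$|k_{\varphi_n}(I)-k(I)|\lesssim\lambda^{n-l}D_n\qquad(l\le n).\tag{5.2}$$
If $l\ge n$, then $k_{\varphi_n}(I)=k(I')+O(D_n)$ for any grid interval $I'$ meeting $I$. Thus (2.2) holds for $k_{\varphi_n}$, with levels truncated at $n$.

Define $\Lambda_n\ge1$ by requiring that the combinatorial distance from $p$ to the grid be $2^{-n+1-\Lambda_n}$. Then $\int_0^1\Lambda_n\,da\lesssim1$.

Let $U$ be an interval centred at $p$, of a fixed small length, so that all $\varphi_n(U)$ have length less than $1/4$. Let $U_n$ be an interval centred at $p$ of level $n$. We assume $N\ge n\ge n_0(M)$, so that $U_n\subset U$. We apply Section 4 with origins at $p$ and at its image.

Let $\varphi^*$ equal $\varphi_N$ on $U_n$. Outside a fixed large multiple of $U_n$, let it be linear with slope $\exp k_{\varphi_N}(U_n)$. Let it be affine on the two remaining intervals. For almost every $a$ it satisfies the hypotheses of Lemma 4.1, with $K=K(M)$.

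**Proposition 5.1.** *We have $(\mathcal T_N-\mathcal T_n)(u_t,\tilde u_t)=O(\lambda^n)$. For $Z\in\{V,W\}$,*
$$(\mathcal T_N-\mathcal T_n)(Z_p,Z_{h(p)})=Q_Z(\varphi^*)+O(\Lambda_nD_n^2+\Lambda_ND_N^2),\tag{5.3}$$
$$|Q_Z(\varphi^*)|\lesssim\sum_{j=n}^ND_j^2+\Lambda_ND_N^2.\tag{5.4}$$

*Proof.* **Step 1: two summation estimates.** For $(x,y)\in U^2$, let $i\le l$ be the smallest and the largest level, rounded to integers, of the three intervals with endpoints in $\{p,x,y\}$. Let $\mathcal P_{i,l}$ be the set of pairs with given $i,l$. For $\varphi=\varphi_n$ or $\varphi_N$,
$$\int_{\mathcal P_{i,l}}\sigma^*_\varphi\,dL\lesssim\lambda^{l-i}.\tag{5.5}$$

If $[x,y]$ is the smallest interval, cover the range of $x$ by intervals $I$ of level $l$. Each carries pairs of total $L$-mass $O(1)$. The sum of the squared relative lengths of the $I$, or of the $\varphi(I)$, is $O(\lambda^{l-i})$ by (2.1). If $[p,x]$ or $[p,y]$ is smallest, the $L$-mass itself is $O(\lambda^{l-i})$. In both cases $|s|\lesssim1+l-i$. The same proof works for the pullback of $L$ by $\varphi$.

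If $i>n+\Lambda_n$, then $p,x,y$ lie in one grid interval, where $\varphi_n$ is affine. We will repeatedly use
$$\sum_{i\le n+\Lambda_n}\ \sum_{l\ge i}\lambda^{\,l-i+(n-l)^+}\lesssim\Lambda_n.\tag{5.6}$$
This remains true after inserting the factors $2^{C\gamma(l-i)}$ and $2^{C\gamma(n-i)^+}$ that come from (2.2).

Call a pair *regular* if the fields are $u_t,\tilde u_t$, or if the pair is outside $U^2$ modulo translations. On regular pairs near the diagonal, $\sigma=O(|x-y|^2)$ with gradient $O(|x-y|)$, and likewise for the second field. Away from the diagonal there are only integrable logarithmic singularities. Hence the regular pairs with $[x,y]$ of level about $l\in\mathbb Z$ satisfy
$$\int(|\sigma|+|\sigma^\varphi|)(1+|k_\varphi|)\,dL\lesssim\lambda^{|l|}.\tag{5.7}$$

**Step 2: moving the centre.** Write $\varphi=\varphi_n$. We show that replacing $Z_{h(p)}$ by $Z_{\varphi(p)}$ changes $\mathcal T_n$ by $O(\Lambda_nD_n^2)$.

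Let $I_0$ be the grid interval containing $p$. By (2.1) and (2.2), $|h(p)-\varphi(p)|\lesssim|hI_0|D_n$. For $q$ between these two points, $\mathcal T_n(Z_p,Z_q)$ has derivative
$$\sum_B(\tilde m-m)\cdot\big(\text{$L$-mean of }\partial_q\sigma_{Z_q}\text{ on }\tilde B\big).$$
In coordinates centred at $q$,
$$\partial_q\sigma_{V_q}=\frac{2\log|X/Y|}{X-Y}-\frac1X-\frac1Y,$$
which is $O(E/\min(|X|,|Y|))$. The same bound holds for $W$ away from $X=0$ and $Y=0$.

If a side of $B$ meets $I_0$, the mean is $O(\Lambda_n/|hI_0|)$. This follows by taking the principal value for $V$, and by including the point mass at $q$ for $W$.

Also $|\tilde m-m|\lesssim(m+\tilde m)\,2^{2\gamma(n-i)}D_n$. By (5.5), the boxes of type $(i,l)$ therefore contribute $O(\Lambda_n\lambda^{l-i}\lambda^{n-l}D_n^2)$, where $i\le l\le n+O(1)$. These terms sum to $O(\Lambda_nD_n^2)$. Regular boxes contribute $O(\Lambda_n\lambda^n)$.

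**Step 3: from sums to integrals.** Let $(v,\tilde v)$ be $(u_t,\tilde u_t)$ or $(Z_p,Z_{\varphi(p)})$. Write $\sigma=\sigma_v$ and $\sigma^\varphi=\sigma_{\tilde v}\circ(\varphi\times\varphi)$. The pullback of $L$ by $\varphi$ has density
$$R=\varphi'(x)\varphi'(y)\,e^{-2k_\varphi([x,y])}$$
with respect to $L$. Integrating over $\mathbb R^2$ modulo integer translations, set
$$\mathcal A_n=\iint\big[\sigma^\varphi(R-1)-\sigma\log R\big]dL.$$
We have
$$\frac{\sigma_v}{(x-y)^2}=\partial_x\partial_y\frac{v(x)-v(y)}{x-y},$$
so the marginals of $\sigma_v\,dL$ vanish. The same holds for $\tilde v$. Thus the terms containing $\varphi'$ drop out, and
$$\mathcal A_n=\iint\big[2\sigma k_\varphi-\sigma^\varphi+\sigma\big]dL.\tag{5.8}$$

Put $\zeta=R\,m/\tilde m$ on each box. On pairs in equal or adjacent grid intervals, put $\zeta=R$. Comparing the definitions box by box gives
$$\mathcal A_n-\mathcal T_n=\iint\big[(\sigma^\varphi-\sigma)(\zeta-1)+\sigma\,(\zeta-1-\log\zeta)\big]dL.$$
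If $[x,y]$ has level $l'$, then (2.3) and (5.2) give $|\log\zeta|\lesssim\lambda^{(n-l')^+}D_n$. Also $\zeta=1$ when $x,y$ lie in the same grid interval.

By (4.4)–(5.6), the pairs in $U^2$ contribute $O(\Lambda_nD_n^2)$. By (5.7), the regular pairs contribute $O(\lambda^n)$. Steps 2 and 3 apply equally to $N$. It remains to estimate $\mathcal A_N-\mathcal A_n$.

**Step 4: comparing the two grids.** We use (5.8). Let $w^{(n)}$ and $w^{(N)}$ be the functions of Section 4 for $\varphi_n$ and $\varphi_N$. By (2.1), (2.2) and (5.2),
$$\int_U|w^{(N)}-w^{(n)}|\,(1+|\log|X||)\,dX\lesssim\lambda^n.\tag{5.9}$$

On regular pairs of level $l$, replacing $\varphi_n$ by $\varphi_N$ changes the integral by $O(\lambda^{|l|+(n-l)^+})$. For $l\ge n$ this is (5.7). For $l<n$, the image points move by a proportion $O(\lambda^{n-l})$ of their distance, and the centre moves by $O(\lambda^n)$. The change in the logarithmic terms is covered by (5.9). The total is $O(\lambda^n)$, which proves the assertion about $u_t$.

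On $U^2$ we use (4.1). By (4.2), the terms linear in $w$ integrate to $\int_Uw(X)\,O(1+|\log|X||)\,dX$, with a weight that does not depend on $\varphi$. By (5.9) they change by $O(\lambda^n)$. So
$$\mathcal A_N-\mathcal A_n=\iint_{U^2}(\Phi_{\varphi_N}-\Phi_{\varphi_n})\,dL+O(\lambda^n).$$

Outside $U_n^2$ we have $i\le n+O(1)$. Up to the harmless factors in (5.6), we also have $\delta_{\varphi_n},\delta_{\varphi_N}\lesssim D_n$ and $\delta_{\varphi_n\varphi_N}\lesssim\lambda^{(n-l)^+}D_n$. By the last estimate in (4.4), this region contributes $O(D_n^2)$.

On $U_n^2$, the integral of $\Phi_{\varphi_n}$ is $O(\Lambda_nD_n^2)$, and $\Phi_{\varphi_N}=\Phi_{\varphi^*}$.

Finally, the integral of $\Phi_{\varphi^*}$ outside $U_n^2$ is $O(D_n^2)$. Indeed, the two added affine pieces have log-slopes within $O(D_n)$ of the outer one. Pairs within a bounded multiple of $U_n$ are handled as in (5.5). The integrand vanishes when both points lie in the outer linear region. For the remaining pairs, $L_\pm(s)$ decays exponentially in $|s|$.

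This proves (5.3). Summing $|\Phi|\lesssim\sigma^*\delta^2$ over the sets $\mathcal P_{i,l}$ with $n-O(1)\le i\le N+\Lambda_N$ gives (5.4). ∎

## 6. Proof of Theorem D

Lemma 4.1 controls the conjugacy near the singular points. We first transfer this control to the whole circle.

Given $L_0$, let $\omega_j(t,p)$ be the oscillation of $k([p,x])$ as $x$ ranges over the points, on both sides of $p$, for which $[p,x]$ has level in $[j-L_0,j+L_0]$.

**Lemma 6.1.** *For every $\eta>0$ there are $L_0$, $j_0$ and $C_\eta$ such that, for $j\ge j_0$,*
$$d_j\le\eta D_j+C_\eta\int_{\mathbb T^2}\omega_j\,d(|\nu|+|\kappa|).$$

*Proof.* We choose large constants $L_1,L_2,L_0,j_0$, in this order.

Let $I,G$ be adjacent intervals at time $t_0$, with levels in $[j-2,j+2]$. Add the next interval $J$, of level $j-L_1$, and let $T$ be their union. The cross-ratio $\chi$ is bounded away from $0$ and $\infty$, independently of $L_1$. By (2.3),
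$$|k(I)-k(G)|\lesssim|\tilde m-m|+\lambda^{L_1}D_j.$$
Follow this box for a time $C2^j$. We estimate the total variation of $\tilde m-m$ using (3.1).

The smooth parts, and the passes at a definite distance from $p$, give sums of $|T|^2+|hT|^2$. Their total is at most $C(L_1)\lambda^j$.

Consider a pass whose interval $[p,x_1]$ has level $i\le j-L_2$, where $x_1$ is an endpoint of $T$. For $W_p$ we have $\dot m=0$. For $V_p$, $\dot m$ is $|I||J|/|x_1-p|^2$ times a fixed smooth function of the ratios of $|I|,|G|,|J|$ to $|x_1-p|$. So this pass contributes to $\dot{\tilde m}-\dot m$ at most
$$C\Big(\frac{|T|^2}{|[p,x_1]|^2}+\frac{|hT|^2}{|h[p,x_1]|^2}\Big)\,2^{2\gamma(j-i)}D_j.$$
By bounded overlap and (2.1), all such passes contribute at most $C(L_1)\lambda^{L_2}D_j$.

For each $(t,p)$ there remain at most $C(L_2)$ *near* passes. Let $X_1,\dots,X_4$ be the endpoints of such a pass, relative to $p$. Both $m$ and $\dot m$ are functions of the $X_i$, homogeneous of degree zero. After rescaling, the configuration lies in a compact set of ordered quadruples. There the partial derivatives of these functions are $O(1+|\log|X_i||)$.

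The second configuration is $X_ie^{w(X_i)}$. At most one of the four points has level greater than $j+L_0$, and (2.1) and (2.2) bound its effect. We obtain
$$|\tilde m-m|+|\dot{\tilde m}-\dot m|\le C(L_2)\big(\omega_j(t,p)+\lambda^{L_0}D_j\big),\tag{6.1}$$
where the derivatives are those produced by $Z_p$ and $Z_{h(p)}$.

Integrating against $|\nu|+|\kappa|$ shows that the total variation of $\tilde m-m$ satisfies the bound in the lemma.

Finally, every $(t,p)$ has a near pass during the time interval considered. At that pass, (6.1) bounds $|\tilde m-m|$ itself. Average over $(t,p)$ with respect to $\nu^+$, whose mass is at least $1/M$. This bounds $|\tilde m-m|$ at time $t_0$. ∎

*Proof of Theorem D.* Write $S=\sum_{j=n}^ND_j^2$ and $R_0=D_n^2+D_N^2$, with $N\ge n\ge\max(n_0,j_0)$. From the definition of $D_j$,
$$S\le C_0\Big(\sum_{j=n}^Nd_j^2+R_0\Big).\tag{6.2}$$
Fix $\eta$ with $2\eta^2C_0\le1/4$, and take $L_0$ from Lemma 6.1.

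Subtract (5.1) for $n$ from (5.1) for $N$. Because $h_t$ matches the measures, Proposition 5.1 applies under the integrals. The terms coming from $\nu^-$ and $\kappa$ are bounded by (5.4). Lemma 4.1 then gives
$$\int_{\mathbb T^2}\int_0^1\mathcal O(\varphi^*)\,da\,d\nu^+\lesssim\varepsilon S+R_0.\tag{6.3}$$

Next we bound $\omega_j$ in terms of $\mathcal O$. Let $\eta'>0$. By (2.3), in the range defining $\omega_j$, the function $k([p,x])$ differs by at most $\eta'D_j$ from its mean over a sufficiently short interval of $\tau=\log|x-p|$.

By (5.2), these means differ from those for $\varphi_N$ by $O(\lambda^{N-j}D_N)$. The differences between the means for $\varphi_N$, on one side of $p$ or on opposite sides, are bounded by a constant times the square root of the corresponding part of $\mathcal O(\varphi^*)$. For this we need $j$ to be at more than a fixed distance from $n$ and from $N$. The remaining values of $j$ contribute $O(R_0)$.

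The ranges for different $j$ have bounded overlap. Therefore
$$\sum_{j=n}^N\omega_j^2\le C\eta'^2S+C(\eta')\big(\mathcal O(\varphi^*)+R_0\big).$$
Integrate this against $\nu^+$ using (6.3). Against $\nu^-+|\kappa|$ use simply $\omega_j\le C(L_0)D_j$. Lemma 6.1 and the Cauchy–Schwarz inequality yield
$$\sum_{j=n}^Nd_j^2\le\big(2\eta^2+C\eta'^2+C(\eta')\varepsilon\big)S+C(\eta')R_0.$$
Choose $\eta'$, and then $\varepsilon$, so that the coefficient of $S$ is at most $1/(2C_0)$. By (6.2),
$$\sum_{j=n}^Nd_j^2\lesssim D_n^2+D_N^2.$$

The right side is bounded, so $\sum d_j^2<\infty$, and hence $D_N\to0$. Letting $N\to\infty$ and enlarging the constant, we get for all $n\ge0$
$$\sum_{j\ge n}d_j^2\lesssim D_n^2\lesssim4^{-\gamma n}+\sum_{j\ge0}2^{-\gamma|n-j|}d_j^2 .$$

Let $0<\theta\le\gamma/4$. Multiply by $c_n=4^{\theta\min(n,m)}$ and sum over $n$. This gives
$$\frac1{4\theta}\sum_{j\ge1/\theta}c_jd_j^2\le C'\Big(1+\sum_{j\ge0}c_jd_j^2\Big),$$
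where all sums are finite and $C'$ is independent of $m$ and $\theta$. Take $\theta\le1/(8C')$ and let $m\to\infty$. Then $\sum_j4^{\theta j}d_j^2\lesssim1$, which proves Theorem D, and with it Theorem A. ∎

## 7. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Let $\mathcal K$ be the set of $1$-periodic families $H_t$ of lifts of $K$-quasisymmetric circle homeomorphisms that satisfy $H_0(0)=0$ and
$$|H_t(b+\rho t)-H_s(b+\rho s)|\le C_1|t-s|.$$
Here $K$ comes from Proposition 2.1 and $C_1$ is large. This set is convex, and compact in the uniform topology.

Given $H\in\mathcal K$, form the field (1.1) with the measures $(H_t)_*\nu_t^0$, $(H_t)_*\kappa_t^0$ and smooth part $u_t+c$. By continuity, some $c$ gives rotation number $\rho$, and $|c|$ is bounded independently of $H$.

By Proposition 2.1 the time-one map is then conjugate to an irrational rotation. Changing $c$ moves this map strictly up or down, and therefore changes its rotation number. So $c$ is unique.

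Let $H'$ be the linearization with $H_0'(0)=0$. It belongs to $\mathcal K$ if $C_1$ is large enough. The map $H\mapsto H'$ is continuous, by compactness and the uniqueness of $c$ and $H'$. Schauder's theorem provides a fixed point. ∎

Here is the example announced in the introduction. Take distinct points $b_i\in\mathbb T$ and orders $\alpha_i>1$ with $\Sigma=\sum\log\alpha_i<\infty$. Take disjoint time intervals in $[0,1]$ of lengths $(\log\alpha_i)/\Sigma$. On the $i$-th one put $\nu^0_t=\Sigma\,\delta_{b_i+\rho t}$, and put $\kappa^0=0$.

Let $r(t)$ be the distance from a solution $x(t)$ to a nearby one. By dominated convergence,
$$\frac{d}{dt}\log r=\big(\nu_t(\{x(t)\})+o(1)\big)\log r\qquad(r\to0).$$
So the time-one map given by Theorem B has local exponent exactly $\alpha_i$ at $H_0(b_i)$.

*Proof of Corollary C.* Let $P_i$ be the time-$\log\alpha_i$ map of $V$. Extend the local chart at the first critical point to a $C^3$ circle diffeomorphism $\psi_0$. Then $f\circ\psi_0^{-1}\circ P_1^{-1}$ is a translation near $0$, and it has one critical point fewer than $f$. By induction,
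$$f=\psi_r\circ P_r\circ\cdots\circ\psi_1\circ P_1\circ\psi_0,$$
with $C^3$ diffeomorphisms $\psi_i$.

Each $\psi_i$ is generated by a time-dependent $C^3$ field, through the linear isotopy from the identity. Running the $2r+1$ factors in consecutive time intervals of equal length gives a singular flow of defect zero whose time-one map is $f$. Its atoms lie on the solutions that start at the critical points.

Do the same for $\tilde f$, with the matching order of critical points and a lift with the same rotation number. The conjugacy then matches the measures, and Theorem A applies. ∎

## 8. Concluding remarks

Theorem A leaves three natural problems unsettled.

First, bounded type is used in Proposition 2.1 and Lemma 6.1. The conclusion $C^{1+\beta}$ fails for some unbounded rotation numbers even with one cubic critical point [FM]. We do not know whether $C^1$ rigidity holds for every irrational rotation number when there are infinitely many critical points.

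Second, cusps and breaks are only allowed as a small perturbation, and the threshold $\varepsilon$ depends on $M$. We make no claim about large defect.

Third, the monotonicity in Lemma 4.1 concerns homeomorphisms. A fold $|x|^\alpha$ identifies the two sides of the critical point, and we have not obtained an analogous inequality for it. Feigenbaum universality for arbitrary real exponents therefore remains beyond the present method.
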